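# Optimal Johnson–Lindenstrauss and restricted isometry maps in O(n log m) time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all m ≤ n we construct a random m × n matrix that can be applied in O(n log m) operations and embeds every set with the Gaussian distortion bound, up to an absolute constant. This gives fast Johnson–Lindenstrauss maps and fast restricted isometries with the optimal number of rows in the whole parameter range. Earlier constructions achieved optimal dimension and near-linear time together only for m up to about √n. We also construct optimal-dimension oblivious embeddings of d-dimensional subspaces that cost O(n log log d) per vector. For circuits of plane rotations that halve the dimension, both running times are optimal.

## 1. Introduction

A sketch S ∈ ℝ^{m×n} should have as few rows as a Gaussian matrix and be nearly as cheap to apply as reading the input. This is the aim of the multisketching used by Higgins, Szyld, Boman and Yamazaki [HSBY] for randomized QR. They compose a CountSketch with a Gaussian matrix, which costs O(nd + d⁴) on an n × d input and helps only when n ≫ d².

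The benchmark is Gordon's theorem [Go]. For a set T of unit vectors, let w(T) = E sup_{x∈T} ⟨g,x⟩ be its Gaussian width. A Gaussian matrix with O(w(T)²/ε²) rows preserves all norms in T within 1 ± ε. There are three main cases:

- N vectors need m = O(ε⁻² log N). This is the Johnson–Lindenstrauss (JL) lemma.
- All k-sparse vectors need m = O(ε⁻² k log(en/k)). This is the restricted isometry property (RIP).
- A d-dimensional subspace needs m = O(ε⁻² d).

For fixed ε these dimensions are optimal. Whether they can always be reached in time O(n log n) has been open for JL and RIP since the work of Ailon and Chazelle [AC].

### Best previous results

**Optimal dimension.** Ailon and Liberty [AL1] obtained JL in time O(n log m) for m ≤ n^{1/2−γ}. Bamberger and Krahmer [BK], and Ailon and Rauhut [AR] for RIP, reached √n up to logarithms. Jain, Pillai, Sah, Sawhney and Smith [JPSSS] obtained time

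$$O\big(n\log n+\min\{n\log N,\ \varepsilon^{-2}\log^2N\,(\log\log N)^2\log^3n\}\big).$$

For fixed ε and m ≫ √n, this is m² up to logarithms. The recent results of Chiclana [Ch] do not go beyond the square-root range either.

**Time O(n log n).** Beyond that range, the known fast constructions use extra logarithmic factors in the number of rows [AL2, KW, NPW, HR, BIK]. For general sets, Oymak, Recht and Soltanolkotabi [ORS] lose a factor log⁴n, and Sun and Xu [SX] lose log⁴(w(T)/ε). Question I of [SX] asks whether Hadamard-based embeddings can attain the Gaussian bound.

**Subspaces.** Heidary's proof of the Nelson–Nguyen conjecture [He] gives optimal dimension with failure probability δ, at cost O(n log(d/δ)/ε) per dense vector. Yang [Ya] obtains cost O(n log n) at fixed δ. For fixed ε, δ and n ≥ d^{1+γ}, composing these with Cohen's embedding [Co] costs O_γ(n). To our knowledge, the best bound valid for all n was O(n log d).

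### New results

Throughout, C and c are positive absolute constants that may change from line to line. Cost means the number of real arithmetic operations.

**Theorem 1.** For all 1 ≤ m ≤ n there is a random m × n matrix S with the following properties. Both S and Sᵀ can be applied at cost O(n log 2m). For every set T of unit vectors in ℝⁿ and every u ≥ 1, with probability at least 1 − e^{−u},

$$\sup_{x\in T}\big|\,\|Sx\|-1\big|\le C\,\frac{w(T)+\sqrt u}{\sqrt m}.$$

A set of N unit vectors has width at most √(2 log N). The k-sparse unit vectors have width O(√(k log(en/k))). Theorem 1 therefore gives **JL with m = O(ε⁻² log N) and RIP with m = O(ε⁻² k log(en/k)), in time O(n log m), for all N, k and ε.** If this m exceeds n, use the identity. The matrix is built from Hadamard blocks, signs and permutations, so it also answers the question of [SX] for embeddings made from these ingredients.

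For subspaces we can go faster.

**Theorem 2.** Let d ≤ n and ε, δ ∈ (0, 1/4). There is a random matrix S with n columns and O((d + log(1/δ))/ε²) rows with the following properties. For every d-dimensional subspace, with probability at least 1 − δ, all x in it satisfy

$$(1-\varepsilon)\|x\|^2\le\|Sx\|^2\le(1+\varepsilon)\|x\|^2.$$

If x has nnz(x) nonzero entries, then computing Sx costs

$$O\Big(\operatorname{nnz}(x)+\min\Big\{n,\frac{d^2}{\varepsilon^2\delta}\Big\}\,\log\frac{\log(d/\delta)}{\varepsilon}\Big).$$

The cost per coordinate is thus at most the logarithm of the Nelson–Nguyen sparsity. In the algorithm of [HSBY], a triangular R with κ(VR⁻¹) = O(1) can now be computed in O(nd log log d + d³) operations, for a full-rank n × d matrix V of any aspect ratio.

Both theorems rest on an uncertainty principle. Write ‖W‖_{[k]} for the largest operator norm of a k × k submatrix of W.

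**Theorem 3.** There is an absolute constant A₀ such that, for every power of two n, an explicit random procedure produces an orthogonal n × n matrix U with the following properties. Both U and Uᵀ can be applied at cost O(n log n). With probability at least 1 − min{1/100, C exp(−n^{1/7})},

$$\|U\|_{[k]}\le A_0\,(k/n)^{1/60}\qquad\text{for all }1\le k\le n.\tag{1}$$

The Hadamard matrix, in contrast, has submatrices of norm 1 already at k ≈ √n.

**Scope.** Call an output of this procedure that satisfies (1) a *seed*. Theorem 1 uses one fixed seed and Theorem 2 uses at most two. Any seed works, for all T and u. If the seed is drawn at random, its failure probability must be added once. For Theorem 1 this is at most min{1/100, C exp(−cm^{1/7})}. We do not know how to certify a seed efficiently. Our constants are very large, and we make no claim about practical speed.

## 2. Notation and standard tools

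We write ‖·‖ for the Euclidean and operator norms. The Euclidean norm of the k largest entries of x is ‖x‖_{(k)}; every other entry has magnitude at most ‖x‖_{(k)}/√k. A *sign matrix* is diagonal with independent uniform ±1 entries. H_b is the normalized Walsh–Hadamard matrix. It is symmetric and orthogonal, and costs O(b log b) to apply.

We use the basic properties of the subgaussian norm ‖·‖_{ψ₂} from [Ve, Ch. 2], and the following facts.

**(T1) Hoeffding's inequality.** For independent signs ξᵢ, we have |Σ ξᵢaᵢ| ≤ ‖a‖√(2u) with probability at least 1 − 2e^{−u}. In particular, if the sign matrix D is independent of (v,g) and ‖v‖ ≤ 1, then |⟨v,Dg⟩| ≤ ‖g‖_∞√(2u) with this probability.

**(T2) Nets** [Ve, Ch. 4]. Put ℓ(k) = k log(en/k). Taking a 1/4-net on each support gives a set 𝒩_k of at most e^{4ℓ(k)} k-sparse unit vectors such that

$$\|W\|_{[k]}\le2\max_{x,y\in\mathcal N_k}|\langle y,Wx\rangle|,\qquad \|z\|_{(k)}\le2\max_{v\in\mathcal N_k}|\langle v,z\rangle|.$$

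**(T3) Talagrand's concentration inequality** [Ta]. A convex λ-Lipschitz function of independent signs exceeds its median by more than 4λ√u with probability at most 4e^{−u}.

**(T4) Majorizing measure theorem** [Ve, Thm 8.6.1]. For finite T there are sets T_j ⊂ T with |T_j| ≤ 2^{2^j} such that Σ_{j≥0} 2^{j/2} dist(x,T_j) ≤ Cw(T) for all x ∈ T.

**(T5) Generic chaining** [Ve, Thms 8.5.5 and 8.6.1]. Let T be a subset of the unit ball containing 0, and let L be a matrix. Suppose a centered process satisfies Z₀ = 0 and ‖Z_x − Z_y‖_{ψ₂} ≤ ‖L(x−y)‖ on T. Then

$$\sup_{x\in T}|Z_x|\le C(\|L\|_F+\sqrt u\,\|L\|)$$

with probability at least 1 − 2e^{−u}. This form uses w(LT) ≤ ‖L‖_F.

## 3. The uncertainty principle

Two layers of small Hadamard blocks turn a sparse vector into flat pieces plus the image of a much sparser vector. Random signs control the flat pieces, and one recursive call controls the sparser vector. The level that handles sparsity n/K costs O(n log K) and replaces K by K^{1+c}. The costs therefore form a geometric series.

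Combining local uncertainty principles with expanders is an idea of Guruswami, Lee and Razborov [GLR]. The shape of the recursion recalls Spielman's codes [Sp]. The first lemma uses the head–tail split of Krahmer and Ward [KW].

**Lemma 4.** Let A, W, B be fixed orthogonal n × n matrices, let D, D′ be independent sign matrices, and let 1 ≤ t, k ≤ n. With probability at least 1 − 4e^{−t},

$$\|ADWD'B\|_{[t]}\le2\|W\|_{[k]}+C\sqrt{\ell(t)/k}.$$

*Proof.* Fix x, y ∈ 𝒩_t. Write Bx = x₀ + x₁ and Aᵀy = y₀ + y₁, where x₀ and y₀ hold the k largest entries. Then ‖x₁‖_∞, ‖y₁‖_∞ ≤ k^{−1/2}, and

$$\langle y,ADWD'Bx\rangle=\langle Dy_0,WD'x_0\rangle+\langle Dy_1,WD'x_0\rangle+\langle DA^Ty,WD'x_1\rangle.$$

The first term has magnitude at most ‖W‖_{[k]}. Apply (T1) with u = 9ℓ(t) to the other two, using D and D′ respectively. A union bound over at most e^{8ℓ(t)} pairs and (T2) finish the proof. ∎

**Lemma 5.** Partition [n] into blocks of size b ≥ 4, and let h be a positive integer with n ≥ 8b³h. With probability at least 1 − e^{−4h}, a uniform permutation Π satisfies

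$$|\Pi(\Omega)\cap\Omega'|<8h\quad\text{whenever }\Omega,\Omega'\text{ are unions of at most }2h\text{ blocks}.\tag{2}$$

*Proof.* It suffices to consider unions of exactly 2h blocks. There are at most (en/(2hb))^{4h} such pairs. Each violates (2) with probability at most

$$\binom{2hb}{8h}\Big(\frac{2hb}{n}\Big)^{8h}\le\Big(\frac{ehb^2}{2n}\Big)^{8h}.$$

The product of these bounds is (e³hb³/(8n))^{4h} ≤ (e³/64)^{4h} ≤ e^{−4h}. ∎

**Lemma 6 (one level).** Let q ≥ 8, s and n be powers of two with q² ≤ s ≤ n/q¹⁴. Put b = q⁵, h = s/q² and H = I_{n/b} ⊗ H_b. Take a uniform permutation Π and sign matrices D₁, …, D₄, all independent, and set

$$B=D_2H\Pi D_1H,\qquad B'=D_4H\Pi D_3H.$$

For every fixed orthogonal W, with probability at least 1 − Ce^{−h},

$$\|B'^TWB\|_{[s]}\le4\|W\|_{[s/q]}+C\sqrt{\frac{\log(en/h)}{q}}.$$

*Proof.* Since n/h ≥ q¹⁶ ≥ 8b³, Lemma 5 applies. Fix Π satisfying (2).

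Let ‖x‖ ≤ 1. Call a block *heavy* for x if x has squared norm greater than 1/h on it. Call it *crowded* if x has more than q² nonzero entries in it. There are at most h heavy blocks. Let x^{bad} be the restriction of x to its heavy or crowded blocks, and put x^{good} = x − x^{bad}. Each block of x^{good} has ℓ₁ norm at most q/√h, so

$$\|Hx^{\rm good}\|_\infty\le\frac{q}{\sqrt{bh}}=\frac1{\sqrt{qs}}.\tag{3}$$

Now let x be an s-sparse unit vector. It has at most s/q² = h crowded blocks. Hence x^{bad} and D₁Hx^{bad} are supported in a union Ω of at most 2h blocks, and z = ΠD₁Hx^{bad} is supported in Π(Ω).

The vector z has fewer than h crowded blocks. Otherwise h blocks would contain more than q²h ≥ 8h points of Π(Ω), contradicting (2). So z^{bad} is supported in at most 2h blocks, and a second use of (2) shows that it is 8h-sparse.

Put g₁ = Hx^{good}, g₂ = Hz^{good} and f = z^{bad}. Then

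$$Bx=D_2H\Pi D_1g_1+D_2g_2+D_2Hf.$$

Here g₁ is fixed, while g₂ and f depend only on D₁. Both g₁ and g₂ obey the bound (3), and ‖f‖ ≤ 1. For an s-sparse unit vector y, decompose B′y in the same way, with vectors g₁′, g₂′, f′. Writing v = WD₂Hf, we obtain

$$\begin{aligned}\langle B'y,WBx\rangle={}&\langle B'y,WD_2H\Pi D_1g_1\rangle+\langle B'y,WD_2g_2\rangle\\&+\langle D_4H\Pi D_3g_1',v\rangle+\langle D_4g_2',v\rangle+\langle f',HD_4WD_2Hf\rangle.\end{aligned}$$

Apply (T1) to the first four terms, using D₁, D₂, D₃, D₄ respectively, with u = 9ℓ(s). Outside an event of probability 8e^{−s}, all four are at most C√(log(en/s)/q) in magnitude, for all x, y ∈ 𝒩_s.

The last term has magnitude at most ‖HD₄WD₂H‖_{[8h]}. Apply Lemma 4 with t = 8h and k = s/q = qh. Outside an event of probability 4e^{−8h}, this norm is at most 2‖W‖_{[s/q]} + C√(log(en/h)/q). Now apply (T2). ∎

**Proof of Theorem 3.** If n is below a large absolute constant, take U = I and choose A₀ accordingly. Assume from now on that n is large.

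*Construction.* Define

$$K_0=2^{42},\qquad q_j=2^{\lfloor(\log_2K_j)/14\rfloor},\qquad K_{j+1}=q_jK_j,\qquad s_j=\frac n{K_j},\qquad h_j=\frac{s_j}{q_j^2}.$$

Then q_j ≥ 8 and K_j^{1/28} ≤ ½K_j^{1/14} ≤ q_j ≤ K_j^{1/14}. Let J be the first index with K_J ≥ n^{3/4}. For j < J,

$$n/h_j\le K_j^{8/7}\le n^{6/7}.\tag{4}$$

So h_j ≥ n^{1/7}, and (q_j, s_j) meets the hypotheses of Lemma 6.

Put W_J = H_n. For j = J−1, …, 0, put W_j = B′ᵀW_{j+1}B, where B and B′ are drawn afresh as in Lemma 6 with parameters (q_j, s_j). Let U = W₀.

*Cost.* Level j costs O(n log K_j). Since log K_{j+1} ≥ (29/28) log K_j and K_J ≤ n, the total is O(n log n).

*One scale for each W_j.* Put η_j = ‖W_j‖_{[s_j]}. The entries of H_n have magnitude n^{−1/2}, so η_J ≤ s_J/√n ≤ n^{−1/4} ≤ K_J^{−1/30}. By Lemma 6 and (4), outside an event of probability Ce^{−h_j},

$$\eta_j\le4\eta_{j+1}+CK_j^{-1/30}.$$

Also K_{j+r} ≥ K_j·2^{(29/28)^r−1}. This doubly exponential growth absorbs the factor 4 lost at each level:

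$$\eta_j\le C\sum_{r=0}^{J-j}4^rK_{j+r}^{-1/30}\le CK_j^{-1/30}.$$

*All scales for U.* For each j < J we can write U = A D₄W_{j+1}D₂ A′. Here D₂, D₄ are sign matrices of level j, and the orthogonal matrices A, A′, W_{j+1} are independent of them. Apply Lemma 4 with t = h_j and k = s_{j+1} = q_jh_j. Outside an event of probability 4e^{−h_j},

$$\|U\|_{[h_j]}\le2\eta_{j+1}+C\sqrt{\log(en/h_j)/q_j}\le CK_j^{-1/30}.\tag{5}$$

The h_j are distinct integers, each at least n^{1/7}. So all the exceptional events together have probability at most C exp(−n^{1/7}), which is below 1/100 for large n.

If k > h₀ = 2^{−48}n, then (1) is trivial for A₀ ≥ 2. Otherwise take the largest j < J with k ≤ h_j.

- If j < J−1, then n/k < n/h_{j+1} ≤ K_{j+1}^{8/7} ≤ K_j².
- If j = J−1, then n/k ≤ n ≤ K_J^{4/3} ≤ K_j².

In both cases (5) gives ‖U‖_{[k]} ≤ C(k/n)^{1/60}. ∎

## 4. A fast rotation with Haar-like tails

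We now amplify the exponent 1/60 to the optimal 1/2. Repeated flattening, and the use of the ℓ₄ norm with Talagrand's inequality, follow ideas of Ailon and Liberty [AL1].

Fix an n × n seed U. With independent sign matrices, put

$$F=H_nD_{31}\,(UD_{30})\cdots(UD_1),\qquad Q=F'^TDF,\tag{6}$$

where F′ is an independent copy of F built on the same seed. The matrix Q is orthogonal, and Q and Qᵀ cost O(n log 2n) to apply. The law of Q is invariant under changing the sign of any row or column. Hence its entries are centered and uncorrelated.

**Proposition 7.** For all x, y ∈ ℝⁿ, we have ‖⟨y,Qx⟩‖_{ψ₂} ≤ C‖x‖‖y‖/√n.

*Proof.* Let x, y be unit vectors, and fix an integer 1 ≤ p ≤ n. Since |⟨y,Qx⟩| ≤ 1, it suffices to show that |⟨y,Qx⟩| ≤ C√(p/n) with probability at least 1 − Ce^{−p}.

*Step 1: each factor UD improves flatness.* Call a unit vector z *(α,a)-flat* if ‖z‖_{(k)} ≤ a(k/n)^α for all p ≤ k ≤ n. Suppose z is (α,a)-flat with 0 ≤ α ≤ 1/4. We claim that UDz is (α + 1/120, Ca)-flat with probability at least 1 − 4e^{−p}.

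Fix k ≥ p and v ∈ 𝒩_k. Put cᵢ = (Uᵀv)ᵢzᵢ and γ = α + 1/60 ≤ 1/3. For j ≥ k, (1) gives ‖Uᵀv‖_{(j)} ≤ A₀(j/n)^{1/60}. By Cauchy–Schwarz, the j largest |cᵢ| sum to at most A₀a(j/n)^γ. In particular, the j-th largest is at most A₀a(j/n)^γ/j. So the cᵢ outside the k largest have sum of squares at most

$$A_0^2a^2\sum_{j>k}\frac{(j/n)^{2\gamma}}{j^2}\le\frac{3A_0^2a^2(k/n)^{2\gamma}}{k}.$$

We have ⟨v,UDz⟩ = Σ ξᵢcᵢ. Bound the k largest terms by their absolute sum, and the rest by (T1) with u = 5ℓ(k). A union bound over 𝒩_k shows that, outside an event of probability 2e^{−k},

$$\|UDz\|_{(k)}\le Ca\,(k/n)^\gamma\sqrt{\log(en/k)}\le Ca\,(k/n)^{\alpha+1/120}.$$

Summing the failure probabilities over k ≥ p proves the claim.

*Step 2: an ℓ₄ bound.* Every unit vector is (0,1)-flat. Thirty applications of the claim show that z = (UD₃₀)⋯(UD₁)x is (1/4, C)-flat with probability at least 1 − Ce^{−p}. Condition on such a z. Splitting off its p largest entries gives z = z₀ + z₁ with

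$$\|z_0\|\le C(p/n)^{1/4},\qquad\|z_1\|_\infty\le C(p/n)^{1/4}/\sqrt p.$$

Let 𝒦 = {v : ‖v‖₄⁴ ≤ 6/n}. Since E‖H_nD₃₁z₁‖₄⁴ ≤ 3/n, the distance from H_nD₃₁z₁ to 𝒦 has median zero. This distance is a convex, ‖z₁‖_∞-Lipschitz function of the signs. By (T3), with overall probability at least 1 − Ce^{−p},

$$Fx=v+r,\qquad v\in\mathcal K,\qquad\|r\|^2\le C\sqrt{p/n}.$$

In the same way, F′y = v′ + r′.

*Step 3: the middle signs.* We have |(Fx)ᵢ(F′y)ᵢ| ≤ vᵢ² + vᵢ′² + rᵢ² + rᵢ′². So the vector of products (Fx)ᵢ(F′y)ᵢ splits into a vector of Euclidean norm at most 2√(6/n) and a vector of ℓ₁ norm at most C√(p/n). Finally,

$$\langle y,Qx\rangle=\sum_i\xi_i(Fx)_i(F'y)_i.$$

Apply (T1) with u = p to the first part, and the triangle inequality to the second. ∎

## 5. Proof of Theorem 1

Round m down to a power of two, filling the unused rows with zeros. Pad the input with zeros so that m divides n. This changes only constants. Let Q₁, …, Q_{n/m} be independent m × m copies of (6), and set

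$$S=[\,Q_1\ \ Q_2\ \cdots\ Q_{n/m}\,].$$

Both S and Sᵀ cost O(n log 2m). The side-by-side layout is that of the block Hadamard sketch [BBGL]. Like the sketch of [HSBY], it needs only one reduction when the blocks are distributed among processors.

**One vector.** We use the decoupling argument from the Hanson–Wright inequality [Ve, Ch. 6]. Let x be a unit vector with blocks xᵢ. For a set Λ of block indices, put Y_Λ = Σ_{i∈Λ} Qᵢxᵢ. By Proposition 7 and independence,

$$\mathbb E\exp\langle v,Y_\Lambda\rangle\le\exp(C\|v\|^2/m)\qquad(v\in\mathbb R^m).\tag{7}$$

Let Λ be uniformly random. Since the Qᵢ are orthogonal,

$$Z:=\|Sx\|^2-1=\sum_{i\ne j}\langle Q_ix_i,Q_jx_j\rangle=4\,\mathbb E_\Lambda\langle Y_\Lambda,Y_{\Lambda^c}\rangle.$$

Apply Jensen's inequality, and then (7) for Y_{Λᶜ}. Next use the identity exp(‖v‖²/2) = E exp⟨g,v⟩, with g standard Gaussian in ℝᵐ, and then (7) for Y_Λ. For |λ| ≤ cm this gives

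$$\mathbb Ee^{\lambda Z}\le\mathbb Ee^{C\lambda^2\|Y_\Lambda\|^2/m}\le\mathbb Ee^{C\lambda^2\|g\|^2/m^2}\le e^{C\lambda^2/m}.$$

By Chernoff's bound and polarization, for fixed x, y and t > 0, with probability at least 1 − 4e^{−t},

$$|\langle y,(S^TS-I)x\rangle|\le C\|x\|\|y\|\big(\sqrt{t/m}+t/m\big).\tag{8}$$

**All of T.** This is a standard two-regime chaining argument; compare [MPT, ORS]. By approximation we may assume that T is finite. Take the sets T_j from (T4), with T_j = T for large j. For x ∈ T, let π_jx be a nearest point of T_j, and put Δ_j = π_{j+1}x − π_jx. Then Σ_j 2^{j/2}‖Δ_j‖ ≤ Cw(T).

Let j₀ be the least index with 2^{j₀} ≥ u. For all j ≥ j₀ and x ∈ T, apply (8) with t = 10·2^j to the pairs

$$(\pi_jx,\ \pi_jx),\qquad(\Delta_j,\ \Delta_j),\qquad(\Delta_j,\ \pi_jx+\pi_{j+1}x).$$

Level j involves at most 3·2^{3·2^j} pairs. So all these bounds hold together with probability at least 1 − e^{−u}.

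Let j₁ be the least j ≥ j₀ with 2^j ≥ m, and put θ = (w(T) + √u)/√m. All points of T are unit vectors, so for j₀ ≤ j < j₁,

$$\big|\|S\pi_{j+1}x\|^2-\|S\pi_jx\|^2\big|=|\langle\Delta_j,(S^TS-I)(\pi_jx+\pi_{j+1}x)\rangle|\le C\,2^{j/2}\|\Delta_j\|/\sqrt m.$$

Summing, and using the bound for π_{j₀}x, gives |‖Sπ_{j₁}x‖² − 1| ≤ C(θ + θ²). For a ≥ 0 we have |a−1| ≤ min{|a²−1|, |a²−1|^{1/2}}. Hence |‖Sπ_{j₁}x‖ − 1| ≤ Cθ.

For j ≥ j₁, the bound for (Δ_j,Δ_j) gives ‖SΔ_j‖ ≤ C2^{j/2}‖Δ_j‖/√m. Therefore ‖S(x − π_{j₁}x)‖ ≤ Cθ, and the theorem follows. ∎

## 6. Proof of Theorem 2

We halve the dimension repeatedly, using very small blocks. Let Q be the b × b matrix (6), and put

$$G=[\,I_b\ \ Q\,],\qquad M=G^TG-I=\begin{pmatrix}0&Q\\Q^T&0\end{pmatrix}.$$

Then M is symmetric and centered, and ‖M‖ = 1. For fixed x, y and any scalar random variable φ,

$$\|\langle y,Mx\rangle\|_{\psi_2}\le\frac{C\|x\|\|y\|}{\sqrt b},\qquad\|\mathbb E[\varphi M]\|_F^2\le\frac Cb\,\mathbb E\varphi^2.\tag{9}$$

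The first bound follows from Proposition 7. The second is Bessel's inequality, because the entries of Q are uncorrelated and have variance at most C/b.

A *halving stage* is the n/2 × n matrix Γ = diag(G₁, …, G_{n/(2b)})Π, where the Gᵢ are independent copies of G and Π is an independent uniform permutation. It costs O(n log b).

**Lemma 8.** Let n > b ≥ 4 be powers of two, and let p be an integer with log n ≤ p ≤ b. Let V ∈ ℝ^{n×d} have orthonormal columns. With probability at least 1 − 2ne^{−2p},

$$\|V^T\Gamma^T\Gamma V-I\|\le C\big(\sqrt{d/n}+p/\sqrt b\big).$$

The proof treats the random matrix as a multiplication operator and splits it by its effect on degree. Related operator methods appear in [He, BKNPW].

*Proof.* Let Vᵢ be the 2b × d blocks of ΠV, so that Σ VᵢᵀVᵢ = I. The squared row norms of V lie in [0,1] and have mean d/n. Sampling without replacement has exponential moments no larger than sampling with replacement [Ho, Thm 4]. Hence E exp(‖Vᵢ‖_F²) ≤ exp(4bd/n). Outside an event of probability ne^{−2p}, therefore,

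$$\|V_i\|_F^2\le b\rho\quad\text{for all }i,\qquad\text{where }\rho=4d/n+2p/b.$$

Fix such a Π. Put Xᵢ = VᵢᵀMᵢVᵢ and X_R = Σ_{i∈R} Xᵢ. We must bound X = Σᵢ Xᵢ. Note that ‖X_R‖ ≤ 1 for every R.

*Step 1: few blocks.* We claim that for |R| ≤ p,

$$\mathbb P(\|X_R\|>\theta)\le n^{-2p},\qquad\text{where }\theta=C(\sqrt\rho+p/\sqrt b).\tag{10}$$

For a unit vector x and i ∈ R, round ‖Vᵢx‖ up to a multiple aᵢ of 1/p. Then aᵢ ≤ 1 and Σ aᵢ² ≤ 4. At most (p+1)^p ≤ n^p weight vectors a arise in this way.

Fix a. Let T_a be the set of x in the unit ball with ‖Vᵢx‖ ≤ aᵢ for all i ∈ R. Let L be the matrix obtained by stacking the aᵢVᵢ, so that ‖L‖ ≤ 1 and ‖L‖_F² ≤ 4bρ. For x, y ∈ T_a,

$$x^TX_Rx-y^TX_Ry=\sum_{i\in R}\langle V_i(x-y),M_iV_i(x+y)\rangle.$$

The summands are independent and centered. By (9), their sum has ψ₂ norm at most C‖L(x−y)‖/√b. Apply (T5) with u = 4p², and take a union bound over a. The failure probability is at most 2n^p e^{−4p²} ≤ n^{−2p}, which proves (10).

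*Step 2: decomposition by degree.* Consider the Hilbert space of ℝ^d-valued functions ψ of (Mᵢ), with norm ‖ψ‖_{L²} = (E‖ψ‖²)^{1/2}. Let Eᵢ average over Mᵢ, and put Nᵢ = I − Eᵢ. These are commuting orthogonal projections. They give the orthogonal decomposition

$$\psi=\sum_R\psi_R,\qquad\psi_R=\prod_{i\in R}N_i\prod_{i\notin R}E_i\,\psi.$$

Say that ψ has degree at most p if ψ_R = 0 whenever |R| > p. In that case Σᵢ‖Nᵢψ‖²_{L²} ≤ p‖ψ‖²_{L²}.

Multiplication by Xᵢ commutes with E_j for j ≠ i, and EᵢXᵢEᵢ = 0. Hence

$$X=\mathcal A+\mathcal A^*+\mathcal B,\qquad\mathcal A=\sum_iX_iE_i,\qquad\mathcal B=\sum_iN_iX_iN_i.$$

The operator 𝒜 raises degree by one and 𝒜* lowers it by one. The operator ℬ acts on each component separately, by ℬψ_R = (X_Rψ_R)_R.

*Step 3: the operator 𝒜.* Let ψ have degree at most p. We expand ‖𝒜ψ‖²_{L²} into diagonal and off-diagonal terms.

For fixed v, (9) gives E‖VᵢᵀMᵢv‖² ≤ Cρ‖v‖². Since Eᵢψ is independent of Mᵢ, the diagonal terms sum to at most

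$$C\rho\sum_i\|V_iE_i\psi\|_{L^2}^2\le C\rho\sum_i\|V_i\psi\|_{L^2}^2=C\rho\|\psi\|_{L^2}^2.$$

For i ≠ j, put f = VᵢN_jEᵢψ, f′ = V_jNᵢE_jψ and P = VᵢV_jᵀ. The function XᵢEᵢψ lies in the range of Nᵢ, and likewise for j. Therefore

$$\langle X_iE_i\psi,X_jE_j\psi\rangle_{L^2}=\mathbb E[f^TM_iPM_jf'].$$

Condition on all blocks other than i and j. Then f depends only on M_j and f′ only on Mᵢ. The conditional expectation equals

$$\sum_{\kappa,\lambda,\mu,\nu}\mathbb E[(M_i)_{\kappa\lambda}f'_\nu]\;P_{\lambda\mu}\;\mathbb E[f_\kappa(M_j)_{\mu\nu}].$$

Use ‖P‖ ≤ 1 for the sum over (λ,μ), then Cauchy–Schwarz for the sum over (κ,ν), then the second bound in (9). The result is at most (C/b)(E‖f‖² + E‖f′‖²) in magnitude. Removing the conditioning, the off-diagonal terms sum to at most

$$\frac Cb\sum_{i,j}\|V_iN_j\psi\|_{L^2}^2=\frac Cb\sum_j\|N_j\psi\|_{L^2}^2\le\frac{Cp}b\|\psi\|_{L^2}^2.$$

So 𝒜 has norm at most C√ρ on functions of degree at most p. Since 𝒜* lowers degree, duality gives the same bound for 𝒜*.

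*Step 4: the operator ℬ.* Suppose also that ‖ψ‖ ≤ 1 pointwise. Then ‖ψ_R‖ ≤ 2^{|R|} pointwise. By (10) and ‖X_R‖ ≤ 1,

$$\|\mathcal B\psi\|_{L^2}^2\le\sum_{|R|\le p}\|X_R\psi_R\|_{L^2}^2\le\theta^2\|\psi\|_{L^2}^2+n^{-2p}\sum_{|R|\le p}4^{|R|}\le\theta^2\|\psi\|_{L^2}^2+n^{-p}.$$

The last step uses Σ_{|R|≤p} 4^{|R|} ≤ (1 + 2n/b)^p ≤ n^p.

*Step 5: moments.* Put ζ = C(√ρ + p/√b) with C large, so that ζ ≥ n^{−1/2}. If ζ ≥ 1, the lemma follows from ‖X‖ ≤ 1. Otherwise, Steps 3 and 4 give

$$\|X\psi\|_{L^2}\le\zeta\|\psi\|_{L^2}+\zeta^p.$$

For a fixed unit vector v and j < p, the function X^jv has degree at most j and is pointwise bounded by 1. Iterating gives ‖X^pv‖_{L²} ≤ (p+1)ζ^p ≤ (2ζ)^p. Summing over a basis, E tr X^{2p} ≤ d(2ζ)^{2p}. By Markov's inequality, ‖X‖ ≤ 2eζ outside an event of probability de^{−2p}. ∎

**Proof of Theorem 2.** A CountSketch with O(d²/(ε²δ)) rows preserves all squared norms on the subspace within 1 ± ε/10, with probability at least 1 − δ/3 [NN]. It uses O(1) operations per nonzero input entry. Apply it if it reduces the dimension. After padding, we may assume that n is a power of two and n = O(d²/(ε²δ)).

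Put p = ⌈log(4n/δ)⌉. For a large constant C₁, let m and b be the least powers of two with

$$m\ge C_1\frac{d+\log(1/\delta)}{\varepsilon^2},\qquad b\ge C_1\frac{p^4}{\varepsilon^2}.$$

Apply independent halving stages while the current dimension exceeds max{m,b}. If it then still exceeds m, finish with the sketch of Theorem 1.

Apply Lemma 8 to each stage, conditionally on the earlier ones, with V spanning the current image of the subspace. There are at most 2p stages, and the dimension halves each time. So their distortions sum to at most

$$C\sqrt{d/m}+Cp^2/\sqrt b\le\varepsilon/10.$$

Their failure probabilities sum to at most 4ne^{−2p} ≤ δ/3.

The unit sphere of a d-dimensional subspace has width at most √d. So the final sketch distorts squared norms by at most ε/10, with probability at least 1 − δ/3. The product of all distortion factors lies in [1−ε, 1+ε].

After the CountSketch, the total cost is O(n log b). Since p = O(log(d/(εδ))), we have log b = O(log(log(d/δ)/ε)). ∎

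## 7. Matching lower bounds for rotation circuits

A *rotation sketch of size τ* is an n/2 × n matrix S = √2·PO. Here P selects n/2 coordinates, and O is a product of at most τ plane rotations and any number of signed permutations.

For n a power of two, the sketch of Theorem 1 with m = n/2 has this form with τ = O(n log n). It has RIP of order cn. A halving stage with b = Θ(log²n) has this form with τ = O(n log log n). By Lemma 8 it embeds subspaces of dimension cn. Both sizes are optimal.

**Proposition 9.**

(a) If a rotation sketch of size τ satisfies ‖Sx‖² ≥ ‖x‖²/2 for all k-sparse x, then τ ≥ (n log₂k)/80.

(b) Fix γ ∈ (0,1). Suppose that, on each fixed subspace of dimension at most γn, a random rotation sketch of size τ satisfies ‖Sx‖² ≥ ‖x‖²/2 with probability at least 1/2. Then τ ≥ cn log log n for all n ≥ n₀(γ).

The proof uses Ailon's entropy potential [Ai]. Lower bounds of order m log m for JL in a related model are due to Fandina, Høgsgaard and Larsen [FHL].

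*Proof.* Put Φ(O) = −Σ O_{ij}² log₂ O_{ij}². Signed permutations do not change Φ, and Φ(I) = 0.

A rotation of two rows preserves the sum σ_j of their two squared entries in column j. Those two entries contribute between −σ_j log₂σ_j and −σ_j log₂σ_j + σ_j to Φ. Since Σσ_j = 2, each rotation adds at most 2, and so Φ(O) ≤ 2τ.

The n/2 discarded rows of O lie in ker S. At least n/4 of them contribute at most 8τ/n each to Φ. Put r = 2^{80τ/n}. For such a row x, let x′ keep the entries with xᵢ² ≥ 1/r. Then x′ has at most r nonzero entries, and ‖x − x′‖² ≤ 1/10. Hence

$$\|Sx'\|^2=\|S(x-x')\|^2\le1/5<\|x'\|^2/2.$$

In case (a) this forces k < r, which is the claim.

For (b), the columns of O are unit vectors, so each coordinate lies in at most r of the supports of these vectors x′. We can therefore choose at least n/(4r²) pairwise disjoint supports.

Take a random coordinate subspace that contains each coordinate independently with probability γ/4. Its dimension is at most γn with probability at least 3/4, so S succeeds on it with probability at least 3/8. But S fails whenever the subspace contains one of the chosen supports. Thus

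$$\frac38\le\exp\Big(-\frac{n\,(\gamma/4)^r}{4r^2}\Big).$$

It follows that r ≥ c_γ log n for large n, which proves (b). ∎

These lower bounds concern rotation circuits with m = n/2. We do not know whether general arithmetic circuits can achieve cost O(n).
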